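\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\db}{\bar\partial}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\OL}{\mathcal O_{\mathrm{Lip}}}
\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\uu}{\mathbf u}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Holomorphic solenoids on K\"ahler surfaces]
{Holomorphic solenoids on K\"ahler surfaces without the prequantization condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
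We prove that every K\"ahler class on a compact complex surface, rational or not, is the Ruelle--Sullivan class of a compact minimal lamination by Riemann surfaces, holomorphically immersed in the surface. This holds even if the surface contains no compact curve. It gives the solenoidal Hodge conjecture of Mu\~noz and P\'erez-Marco in dimension two, and versions without integrality of the Chow--Kodaira criterion and of the approximation of positive currents by divisors. The leaves are infinite chains of zero sets of sections of non-holomorphic line bundles, joined by small necks. They are made holomorphic by means of a spectral gap and weighted estimates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\omega)$ be a compact connected K\"ahler surface, with Riemannian metric $g$ and canonical bundle $K_X$. Geometric quantization starts from a Hermitian line bundle $L$ with a Hermitian connection whose curvature satisfies
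\begin{equation}\label{preq}
\frac{i}{2\pi}R^L=\omega .
\end{equation}
By Kodaira's theorem, large multiples of $[\omega]$ are then classes of smooth curves. We do not assume \eqref{preq}. The surface may therefore contain no compact curve at all, as a very general K3 surface does. We look for non-compact curves that represent $[\omega]$ in the following sense.

\begin{defn}
A \textbf{\emph{holomorphic solenoid}} in $X$ is a compact metrizable space $\mathcal S$, laminated by Riemann surfaces with totally disconnected transversals, together with a continuous map $\mathcal S\to X$ that is a holomorphic immersion on each leaf. It is \emph{minimal} if every leaf is dense, and \emph{measured} if it is equipped with a positive holonomy invariant transverse measure.
\end{defn}

Integration along the leaves and then against the transverse measure defines a closed positive $(1,1)$-current on $X$, the current of Ruelle and Sullivan \cite{RS}. We call such currents \textbf{\emph{solenoidal}}. Our main result is the following.

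\begin{thm}\label{t:main}
Let $(X,\omega)$ be a compact connected K\"ahler surface. There are $p_0,C>0$ such that, for each integer $p\ge p_0$, there is a minimal measured holomorphic solenoid in $X$ whose current $T_p$ satisfies
\begin{equation}\label{e:main}
\Big|\frac1p\,T_p(\phi)-\int_X\omega\wedge\phi\Big|\le \frac{C}{\sqrt p}\,\|d\phi\|_{L^\infty}
\end{equation}
for every smooth $2$-form $\phi$. In particular, the solenoidal current $\frac1pT_p$ lies in the class $[\omega]$.
\end{thm}

For an integral symplectic form, Donaldson \cite{Don} constructed approximately holomorphic submanifolds that converge as currents to the form. For a transcendental class, Laeng \cite{La} and Popovici \cite{Po} studied sections of line bundles whose curvature is only approximately of type $(1,1)$. The objects obtained in these ways are not holomorphic. Exactly holomorphic objects in irrational classes are provided by linear foliations of tori, and by the laminar currents of complex dynamics \cite{BLS,Ca}, but these need a special surface and, in the second case, a special class. Immersions cannot be replaced by embeddings in Theorem \ref{t:main} when $X$ has no compact curve. Indeed, an embedded lamination with an atomless transverse measure has self-intersection zero \cite{HM}.

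Mu\~noz and P\'erez-Marco \cite{MP1,MP2} proved that every real homology class of a compact manifold is represented by a smooth immersed solenoid. They proposed the \emph{solenoidal Hodge conjecture}: on a compact K\"ahler manifold, real classes of type $(q,q)$ are represented by complex solenoids. As in the usual Hodge conjecture, signs must be allowed, because these currents are positive. For a surface only $q=1$ is at issue, and the conjecture is a Lefschetz theorem on $(1,1)$-classes with real coefficients.

\begin{thm}\label{t:hodge}
On a compact K\"ahler surface, every class in $H^{1,1}(X,\R)$ is the difference of the classes of two solenoidal currents.
\end{thm}

This has content for projective surfaces too, whenever the Picard number is less than $h^{1,1}$. Our method uses that two curves meet at isolated points, and we do not settle the conjecture in higher dimension.

On a projective manifold, closed positive $(1,1)$-currents with class in the real N\'eron--Severi space are limits of divisors \cite{De82}. With solenoids, the restrictions on the surface and on the class disappear.

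\begin{thm}\label{t:approx}
On a compact K\"ahler surface, every closed positive $(1,1)$-current that has no mass on compact curves is a weak limit of solenoidal currents.
\end{thm}

By the theorems of Chow and Kodaira, a compact complex surface is projective if and only if it contains a curve of positive self-intersection \cite[Chapter IV]{BHPV}. K\"ahler surfaces have a parallel description.

\begin{thm}\label{t:crit}
A compact connected complex surface is K\"ahler if and only if it carries a solenoidal current $T$ with $[T]^2>0$.
\end{thm}

We now describe the proof of Theorem \ref{t:main}. We write $p\omega$ as the average of a bi-infinite sequence of integral forms $p\omega+\beta_m-\beta_{m+1}$, with $\beta_m$ bounded. The corresponding line bundles $L_m$ need not have holomorphic structures. Their $(0,2)$-curvature cannot be removed, but it can be concentrated in small balls. Outside these balls we find a holomorphic structure on $L_m$ and a holomorphic section. Its zero set does not close up in the balls, but continues into the zero set for $L_{m\pm1}$ through a neck $z_1z_2=\tau$. The two ends of a neck carry opposite amounts of $(0,2)$-curvature, so the obstruction is passed along the chain and telescopes.

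The linear analysis follows Kordyukov, Ma and Marinescu \cite{KMM}. They combine a spectral gap with exponential weights to study generalized Bergman kernels, for line bundles with no holomorphic structure. Their estimates depend only on local bounds, which is what we need on $(X,pg)$, whose diameter tends to infinity. The principle that a union of curves can deform when its components cannot comes from algebraic geometry, see \cite{Bl,BHT}. Opening infinitely many nodes under balancing conditions appears in Traizet's work on minimal surfaces \cite{Tr}.

Section \ref{s:prel} introduces the line bundles and proves the linear estimates. The solenoid is constructed in Section \ref{s:proof}. In Section \ref{s:appl} we deduce Theorems \ref{t:hodge}--\ref{t:crit}.

\section{Preliminaries on line bundles and Sobolev spaces}\label{s:prel}

\subsection{A chain of line bundles}
Choose real harmonic forms $\alpha_1,\dots,\alpha_r$ representing a basis of $H^2(X,\Z)$ modulo torsion. Choose Hermitian line bundles $A_j$ with Hermitian connections such that $\frac{i}{2\pi}R^{A_j}=\alpha_j$. Since $\omega$ is harmonic, $\omega=\sum w_j\alpha_j$ for some $w\in\R^r$. Write $pw=\lfloor pw\rfloor+\{pw\}$ componentwise. For $\kappa\in\{0,1\}^r$, put
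\[
L_{p,\kappa}=\bigotimes_j A_j^{\lfloor pw_j\rfloor+\kappa_j}.
\]
Then
\begin{equation}\label{e:curv}
\frac{i}{2\pi}R^{L_{p,\kappa}}-p\omega\quad\text{is bounded in }\mathscr C^\infty(X,g),\text{ uniformly in }p .
\end{equation}

Consider the sequences $\theta=(y_m,\kappa_m,\iota_m)_{m\in\Z}$ with values in $[0,1]^r\times\{0,1\}^r\times\{1,2\}$ such that
\[
y_{m+1}=y_m+\{pw\}-\kappa_m,\qquad \iota_{m+1}\ne\iota_m .
\]
They form a compact shift invariant set. It is non-empty, since one can take $y_m=\{mpw\}$. Fix a minimal closed invariant subset $\Theta=\Theta_p$ and a shift invariant probability measure $\nu$ on $\Theta$.

The space $\Theta$ is totally disconnected. Indeed, if two of its points have the same $(\kappa_m,\iota_m)_m$, their sequences $(y_m)$ differ by a constant vector. By minimality, the supremum over $m$ of each coordinate of $y_m$ is the same for all points of $\Theta$, so this vector is zero. Hence $\Theta$ embeds in a shift on finitely many symbols.

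For $\theta\in\Theta$, set $L_m=L_{p,\kappa_m}$ and $\beta_m=\sum_jy_{m,j}\alpha_j$. The curvature $R_m$ of $L_m$ satisfies
\begin{equation}\label{e:Rm}
\frac{i}{2\pi}R_m=p\omega+\beta_m-\beta_{m+1}.
\end{equation}

\subsection{Weighted estimates}
From now on, distances and norms refer to $g_p=pg$ unless $g$ is indicated. The integer $p$ is large, and constants do not depend on $p$, $\theta$, $m$ or the point of $X$. The manifolds $(X,g_p)$ and the bundles $L=L_{p,\kappa}$ have uniformly bounded geometry, and balls of radius $t$ have volume at most $Ct^4$. For forms, possibly with values in $L$, we use the norms
\[
\|\phi\|_k=\sup_{x\in X}\|\phi\|_{H^k(B(x,1))},
\]
defined with covariant derivatives. Multiplication is bounded for these norms if $k\ge3$, and $\|\cdot\|_5$ controls the $\mathscr C^2$-norm.

Let $\db$ be the $(0,1)$-part of the connection of $L$, acting on $L$-valued forms. Thus $\db^2=(R^L)^{0,2}$. Put $\Box=\db\db^*+\db^*\db$.

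\begin{prop}\label{p:box}
For large $p$, the operator $\Box$ is invertible on $L$-valued $(0,q)$-forms for $q=1,2$, and
\begin{equation}\label{e:box}
\|\phi\|_{k+2}\le C_k\|\Box\phi\|_k,\qquad k\ge0 .
\end{equation}
\end{prop}

\begin{proof}
The K\"ahler identities hold for every Hermitian connection. So does the Bochner--Kodaira--Nakano formula, in which only the $(1,1)$-part of the curvature occurs. Apply it to $(2,q)$-forms with values in $L\otimes K_X^{-1}$. By \eqref{e:curv}, we get $\Box\ge 2\pi q-\mathcal O(p^{-1})\ge2$, a spectral gap as in \cite{MM}.

As in \cite[\S3]{KMM}, we now introduce an exponential weight, $W=e^{-\lambda d(x,\cdot)}$. With $L^2$-norms on $X$,
\begin{align*}
\operatorname{Re}\langle\Box\phi,W^2\phi\rangle
&=\|\db(W\phi)\|^2+\|\db^*(W\phi)\|^2-\|[\db,W]\phi\|^2-\|[\db^*,W]\phi\|^2\\
&\ge(2-C\lambda^2)\|W\phi\|^2 .
\end{align*}
Fix $\lambda>0$ with $C\lambda^2\le1$. Then $\|W\phi\|\le\|W\Box\phi\|$, and the right side is at most $C\|\Box\phi\|_0$ by the volume bound. Taking the supremum over $x$ gives $\|\phi\|_0\le C\|\Box\phi\|_0$. Interior elliptic estimates yield \eqref{e:box}.
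\end{proof}

For a section $\sigma$ of $L$ and an $L$-valued $(0,2)$-form $\psi$, put $D(\sigma,\psi)=\db\sigma+\db^*\psi$. By Proposition \ref{p:box}, $D$ has the right inverse
\begin{equation}\label{e:Q}
Q\phi=(\db^*\Box^{-1}\phi,\ \db\Box^{-1}\phi),\qquad \|Q\phi\|_6\le C\|\phi\|_5 .
\end{equation}

For scalar forms there is no such gap, and we lose a factor $\sqrt p$.

\begin{lemma}\label{l:G}
Let $\mu$ be a scalar $(0,2)$-form with $\int_X\mu\wedge\Omega=0$ for all $\Omega\in H^0(X,K_X)$. Let $G\mu$ be the solution of $\db a=\mu$ of minimal $L^2$-norm. Then $\|G\mu\|_5\le C\sqrt p\,\|\mu\|_5$.
\end{lemma}

\begin{proof}
The solution exists by Serre duality. The operator $G$ is independent of $p$, and is pseudodifferential of order $-1$. So it is bounded on $L^\infty(X,g)$. Rescaling gives $\sup|G\mu|\le C\sqrt p\,\sup|\mu|$. Now use interior estimates for the elliptic system $\db a=\mu$, $\db^*a=0$.
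\end{proof}

Let $B=\{|z|<4\}\subset\C^2$. Denote by $\Pi$ the orthogonal projection of the Hilbert space $H^5(B)$ onto its subspace of holomorphic functions. By the solution of the $\db$-Neumann problem \cite{FK}, there is a bounded linear map $S$ from $\db$-closed $(0,1)$-forms of class $H^5(B)$ to $H^5(B)$ such that $\db S=\mathrm{Id}$. If $\rho$ and $\db\rho$ are of class $H^5(B)$ and $\Pi\rho=0$, then $\rho=(1-\Pi)S\db\rho$, so
\begin{equation}\label{e:ball}
\|\rho\|_{H^5(B)}\le C\|\db\rho\|_{H^5(B)} .
\end{equation}

\subsection{Asymptotically holomorphic sections}
For each $x\in X$, take holomorphic coordinates centered at $x$ and $g$-orthonormal at $x$, obtained by affine changes from a fixed finite atlas. Let $z=z_x=(z_1,z_2)$ be $\sqrt p$ times these coordinates, and let $B_x\subset X$ correspond to $B$. Give $H^0(X,K_X)$ the $L^2$-norm of $g$. For $\Omega\in H^0(X,K_X)$, write
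\begin{equation}\label{e:Omega}
\Omega=p^{-1}\Omega_x(z)\,dz_1\wedge dz_2\quad\text{on }B_x;
\qquad\text{then}\quad \sup_B|\Omega_x|\le C_0\|\Omega\| .
\end{equation}

A sequence of sections $s$ of $L_{p,\kappa}$ is \emph{asymptotically holomorphic} if $|\nabla^js|\le C_j$ and $|\nabla^j\db s|\le C_jp^{-1/2}$ for all $j\ge0$. It is \emph{uniformly transverse} if, for some $\eta>0$ and all large $p$, we have $|\partial s|\ge\eta$ wherever $|s|\le\eta$.

We use two results of Donaldson \cite{Don}. They were extended by Auroux \cite{Au} to asymptotically very ample sequences of line bundles, which include all sequences satisfying \eqref{e:curv}.
\begin{enumerate}
\item[(D1)] There are sections $\ee_x$ of $L_{p,\kappa}$, supported in the chart at $x$, with $|\ee_x|\ge c>0$ on $\{|z|\le8\}$ and
\[
|\nabla^j\ee_x|\le C_je^{-d(x,\cdot)},\qquad |\nabla^j\db\ee_x|\le C_jp^{-1/2}e^{-d(x,\cdot)} .
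\]
These are the usual truncated Gaussian peak sections.
\item[(D2)] For every $\delta'>0$ and every asymptotically holomorphic sequence $s^0$, there is an asymptotically holomorphic, uniformly transverse sequence $s$ with $|s-s^0|\le\delta'$ for large $p$.
\end{enumerate}

\begin{lemma}\label{l:sections}
There is $c_0>0$ with the following property. For every $\delta>0$ and all large $p$, there are disjoint sets $\Lambda^1,\Lambda^2\subset X$ of the same cardinality $n\asymp p^2$, and asymptotically holomorphic, uniformly transverse sections $s_{\kappa,\iota}$ of $L_{p,\kappa}$, $\iota=1,2$, such that:
\begin{enumerate}
\item[(a)] the balls $B_x$, $x\in\Lambda:=\Lambda^1\cup\Lambda^2$, are disjoint;
\item[(b)] $\frac1n\sum_{x\in\Lambda^\iota}|\Omega_x(0)|^2\ge c_0\|\Omega\|^2$ for $\Omega\in H^0(X,K_X)$ and $\iota=1,2$;
\item[(c)] $\|s_{\kappa,\iota}/\ee_x-z_\iota\|_{H^5(B)}\le\delta/2$ for all $x\in\Lambda$.
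\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell\ge20$, and let $\Lambda^1$ be a maximal $3\ell$-separated set. For each of its points choose a point at distance $\ell$, and let $\Lambda^2$ be the set of these. Then $\Lambda$ is $\ell$-separated and each $\Lambda^\iota$ is $4\ell$-dense. This gives (a). It also gives $n\asymp p^2\ell^{-4}$ for large $p$, with constants independent of $\ell$. Covering $X$ by the balls of radius $4\ell$ about $\Lambda^\iota$, we get
\[
\|\Omega\|^2\le C\ell^4p^{-2}\sum_{x\in\Lambda^\iota}\big(|\Omega_x(0)|^2+o(1)\|\Omega\|^2\big).
\]
So (b) holds with $c_0$ independent of $\ell$.

By (D1), $s^0=\sum_{x\in\Lambda}z_{x,\iota}\ee_x$ is asymptotically holomorphic. Let $s_{\kappa,\iota}$ be given by (D2). On $\{|z_x|<8\}$, the function $s_{\kappa,\iota}/\ee_x-z_\iota$ is bounded by $C(e^{-\ell/2}+\delta')$, and its $\db$ is $\mathcal O(p^{-1/2})$ with all derivatives. Interior estimates give (c) once $\ell$ is large and $\delta'$ is small.
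\end{proof}

\section{Proof of the main theorem}\label{s:proof}

We first study a single neck, and then choose the sizes of the necks so that the obstructions cancel. A fixed point argument makes the whole chain holomorphic. The number $\delta$ is fixed in the first two steps, and depends only on $(X,\omega)$.

\subsection{The local model}
Let $\Delta\subset\Delta'\subset B$ be the closed bidisc of radius $1$ and the open bidisc of radius $2$. Fix a smooth function $\chi:\C\to[0,1]$ with $\chi(t)=0$ for $|t|\le\frac12$ and $\chi(t)=1$ for $|t|\ge\frac34$. Put $\chi_j=\chi(z_j)$.

Let $u^1,u^2$ be holomorphic on $B$ and let $\tau\in\C$, with
\begin{equation}\label{e:small}
\|u^j-z_j\|_{H^5(B)}\le\delta,\qquad|\tau|\le\delta .
\end{equation}
Define
\begin{equation}\label{e:model}
\begin{aligned}
U^1&=u^1-\frac{\tau\chi_2}{u^2},&\qquad
b^1&=\frac{\tau\,\chi_1\,\db\chi_2}{u^1u^2-\tau\chi_2},\\
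\gamma^1&=-\frac{\tau(1-\chi_1)\,\db\chi_2}{u^2},&
\mu^1&=\frac{\tau\,\db\chi_1\wedge\db\chi_2}{u^1u^2-\tau\chi_2}.
\end{aligned}
\end{equation}
Define $U^2,b^2,\gamma^2,\mu^2$ by exchanging the indices $1$ and $2$. For small $\delta$, each denominator is bounded away from zero on the support of its numerator. The forms $\gamma^j$ and $\mu^j$ are supported in $\Delta$, and differentiation gives
\begin{equation}\label{e:local}
\db U^j+b^jU^j=\gamma^j,\qquad \db b^j=\mu^j .
\end{equation}
Each of $U^j-u^j$, $b^j$, $\gamma^j$, $\mu^j$ is $\tau$ times a bounded Lipschitz function of $(u^1,u^2,\tau)$ with values in $H^5(B)$, because $H^5(B)$ is a Banach algebra.

\begin{lemma}\label{l:neck}
For small $\delta$, the set $\{U^1=0\}\cap\Delta'$ is a graph over the $z_2$-disc contained in $\{|z_1|<\frac14\}$, and symmetrically for $U^2$. If $\tau\neq0$, then
\[
N=\{u^1u^2=\tau\}\cap\Delta'
\]
is a smooth connected complex curve. In $\Delta'\setminus\Delta$ it is the disjoint union of $\{U^1=0\}$ and $\{U^2=0\}$.
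\end{lemma}

\begin{proof}
The functions $U^j$ and $u^j$ are $\mathscr C^1$-close to $z_j$. This gives the first assertion. It also shows that $(u^1,u^2)$ is a coordinate system, in which $N$ is an annulus in a smooth conic. At a point of $\Delta'\setminus\Delta$ we have, say, $|z_2|>1$. There $U^2\ne0$ and $U^1=(u^1u^2-\tau)/u^2$.
\end{proof}

The next lemma is the conservation law on which the construction rests. For a function holomorphic near $\mathcal A=\{\frac12\le|z_1|,|z_2|\le1\}$, let $\Res$ denote the coefficient of $z_1^{-1}z_2^{-1}$ in its Laurent series.

\begin{lemma}\label{l:flux}
For small $\delta$ and every bounded holomorphic function $h$ on $B$,
\begin{equation}\label{e:flux}
\int_B\mu^1\wedge h\,dz_1\wedge dz_2=-\int_B\mu^2\wedge h\,dz_1\wedge dz_2=4\pi^2\varphi(\tau;h),
\end{equation}
where
\[
\varphi(\tau;h)=\sum_{j\ge1}\frac{\tau^j}{j}\Res\frac{h}{(u^1u^2)^j}.
\]
Moreover, $|\partial_\tau\varphi(\tau;h)-h(0)|\le C\delta\sup|h|$, and $\varphi$ is Lipschitz in $(u^1,u^2)$ with constant $C|\tau|\sup|h|$. Here $C$ is absolute.
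\end{lemma}

\begin{proof}
On $\mathcal A$ we have $|u^1u^2|\ge\frac18\ge2|\tau|$, so
\[
\mu^1=\sum_{j\ge1}\frac{\tau^j}{j\,(u^1u^2)^j}\,\db\chi_1\wedge\db(\chi_2^j).
\]
For $F$ holomorphic near $\mathcal A$ and $k,l\ge1$, Stokes' formula in each variable gives
\[
\int\db(\chi_1^k)\wedge\db(\chi_2^l)\wedge F\,dz_1\wedge dz_2=4\pi^2\Res F .
\]
This proves the formula for $\mu^1$. For $\mu^2$ the two $(0,1)$-forms occur in the opposite order, which changes the sign. The estimates follow from $\varphi(0;h)=0$, $\partial_\tau\varphi=\Res\big(h/(u^1u^2-\tau)\big)$ and $\Res\big(h/(z_1z_2)\big)=h(0)$.
\end{proof}

\subsection{Balancing the necks}
Take the data of Lemma \ref{l:sections}, and fix $\theta\in\Theta$. Put $s_m=s_{\kappa_m,\iota_m}$ and $\Lambda_m=\Lambda^{\iota_m}$, so that $\Lambda=\Lambda_{m-1}\sqcup\Lambda_m$. We shall join the $m$-th and the $(m+1)$-th zero sets at the points of $\Lambda_m$.

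Let $\mathcal U$ be the set of families $\uu=(u_{m,x})_{m\in\Z,\,x\in\Lambda}$ of holomorphic functions on $B$ with
\[
\|u_{m,x}-z_{\iota_m}\|_{H^5(B)}\le\delta .
\]
It is complete for the supremum of the $H^5(B)$-distances. A quantity depending on $\uu$ is said to be $\OL(t)$ if its norm and its Lipschitz constant are both at most $Ct$. For functions and forms, the norm is $\|\cdot\|_5$ on $X$ and the $H^5$-norm on $B$.

Suppose that numbers $\tau_{m,x}$ with $|\tau_{m,x}|\le\delta$ are given for $m\in\Z$ and $x\in\Lambda_m$. Apply \eqref{e:model} in $B_x$ with
\[
u^{\iota_m}=u_{m,x},\qquad u^{\iota_{m+1}}=u_{m+1,x},\qquad\tau=\tau_{m,x}.
\]
Denote the objects with superscript $\iota_m$ by $U_{m,x},b_{m,x},\gamma_{m,x},\mu_{m,x}$, and those with superscript $\iota_{m+1}$ by $U_{m+1,x},b_{m+1,x},\gamma_{m+1,x},\mu_{m+1,x}$. This defines each of them exactly once for every $(m,x)\in\Z\times\Lambda$.

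\begin{prop}\label{p:balance}
If $\delta$ is small and $p$ is large, there are non-zero numbers $\tau_{m,x}(\uu)=\OL(p^{-1})$ such that, for all $m$ and all $\Omega\in H^0(X,K_X)$,
\begin{equation}\label{e:balance}
\sum_{x\in\Lambda_m}\int_X\mu_{m,x}\wedge\Omega=2\pi i\int_X\beta_{m+1}\wedge\Omega .
\end{equation}
They are continuous functions of $\iota_m$, $\beta_{m+1}$ and $(u_{m,x},u_{m+1,x})_{x\in\Lambda_m}$ alone.
\end{prop}

\begin{proof}
Write $V=H^0(X,K_X)$. Choose signs $\zeta_x=\pm1$, $x\in\Lambda$, such that the two functionals
\[
\lambda^\iota(\Omega)=\frac1n\sum_{x\in\Lambda^\iota}\zeta_x\Omega_x(0)
\]
have norm at most $C_0n^{-1/2}$. This is possible since, by \eqref{e:Omega}, the mean of $\|\lambda^\iota\|^2$ over all signs is at most $C_0^2/n$. For a constant $K$ to be chosen and $\xi\in V$ with $\|\xi\|\le K/(2C_0)$, put
\[
\tau_{m,x}=\frac pn\big(K\zeta_x+\overline{\xi_x(0)}\big).
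\]
Then $\frac{Kp}{2n}\le|\tau_{m,x}|\le\frac{3Kp}{2n}$. In particular $0<|\tau_{m,x}|\le\delta$ for large $p$.

By \eqref{e:Omega} and \eqref{e:flux}, equation \eqref{e:balance} reads
\[
\frac1p\sum_{x\in\Lambda_m}\varphi(\tau_{m,x};\Omega_x)=v(\Omega),
\qquad v(\Omega)=\pm\frac{i}{2\pi}\int_X\beta_{m+1}\wedge\Omega ,
\]
where the sign depends on $\iota_m$. We rewrite it as an equation in $V^*$:
\[
A\xi+K\lambda^{\iota_m}+\mathcal R(\xi,\uu)=v,
\qquad (A\xi)(\Omega)=\frac1n\sum_{x\in\Lambda_m}\overline{\xi_x(0)}\,\Omega_x(0).
\]
By Lemma \ref{l:sections}(b), the real linear map $A:V\to V^*$ is invertible and $\|A^{-1}\|\le c_0^{-1}$. By Lemma \ref{l:flux}, the remainder satisfies $\|\mathcal R\|\le C_1\delta K$, and its Lipschitz constants in $\xi$ and in $\uu$ are at most $C_1\delta$ and $C_1K$. Also $\|v\|\le C_1$. The constants $c_0,C_0,C_1$ depend neither on $\delta$ nor on $K$.

Fix $\delta$ so small that $C_1\delta/c_0\le\min\{\frac12,\frac1{4C_0}\}$ and that Lemmas \ref{l:neck} and \ref{l:flux} hold. Fix $K\ge8C_0C_1/c_0$. For large $p$, the map
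\[
\xi\longmapsto A^{-1}\big(v-K\lambda^{\iota_m}-\mathcal R(\xi,\uu)\big)
\]
is a contraction of the ball $\|\xi\|\le K/(2C_0)$. Its fixed point is continuous in the data and uniformly Lipschitz in $\uu$. Since $p/n=\mathcal O(p^{-1})$, the proposition follows.
\end{proof}

\subsection{The fixed point argument}
For $\uu\in\mathcal U$, take $\tau_{m,x}$ from Proposition \ref{p:balance}. Then
\begin{equation}\label{e:sizes}
U_{m,x}-u_{m,x},\quad b_{m,x},\quad\gamma_{m,x},\quad\mu_{m,x}\qquad\text{are all }\OL(p^{-1}).
\end{equation}
We construct a new family $\uu'$ in four steps.

\medskip\noindent\emph{Step 1: concentrating the curvature.}
Put $\mu_m=\sum_{x\in\Lambda}\mu_{m,x}$. At $x\in\Lambda_{m-1}$, formula \eqref{e:flux} gives $\int\mu_{m,x}\wedge\Omega=-\int\mu_{m-1,x}\wedge\Omega$. Hence, by \eqref{e:balance} and \eqref{e:Rm},
\[
\int_X\mu_m\wedge\Omega=2\pi i\int_X(\beta_{m+1}-\beta_m)\wedge\Omega=\int_XR_m^{0,2}\wedge\Omega
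\]
for all $\Omega\in H^0(X,K_X)$. Since $\|R_m^{0,2}\|_5=\mathcal O(p^{-1})$, Lemma \ref{l:G} gives
\[
a_m:=G(\mu_m-R_m^{0,2})=\OL(p^{-1/2}).
\]
The operator $\db_m=\db+a_m$ on $L_m$ satisfies
\begin{equation}\label{e:square}
\db_m^2=\mu_m .
\end{equation}

\noindent\emph{Step 2: local frames.}
On $B_x$ write $\db\ee_x=\vartheta\,\ee_x$. By (D1), $\vartheta=\mathcal O(p^{-1/2})$ with all derivatives. Also $\db\vartheta=R_m^{0,2}$, so $\vartheta+a_m-b_{m,x}$ is $\db$-closed on $B_x$. Put
\[
\ff_{m,x}=\exp\big(-S(\vartheta+a_m-b_{m,x})\big)\,\ee_x .
\]
Then $\ff_{m,x}/\ee_x=1+\OL(p^{-1/2})$ and $\db_m\ff_{m,x}=b_{m,x}\ff_{m,x}$. By \eqref{e:local},
\begin{equation}\label{e:frame}
\db_m(U_{m,x}\ff_{m,x})=\gamma_{m,x}\ff_{m,x}.
\end{equation}

\noindent\emph{Step 3: global sections.}
The form $E_m=\sum_{x\in\Lambda}\gamma_{m,x}\ff_{m,x}$, extended by zero, is $\OL(p^{-1})$. By \eqref{e:Q}, the linear equation
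\[
(\sigma_m,\psi_m)=(s_m,0)+Q\big(E_m-a_m\sigma_m-\db s_m\big)
\]
has a unique solution of class $H^5$, given by a Neumann series. It is in fact of class $H^6$, and
\begin{equation}\label{e:sigma}
\db_m\sigma_m+\db^*\psi_m=E_m,\qquad \sigma_m-s_m=\OL(p^{-1/2}).
\end{equation}

\noindent\emph{Step 4: the new family.}
Define functions on $B$ by
\[
\rho_{m,x}=\sigma_m/\ff_{m,x}-U_{m,x},\qquad u'_{m,x}=u_{m,x}+\Pi\rho_{m,x}.
\]
As $\Pi u_{m,x}=u_{m,x}$, the estimates above give
\[
u'_{m,x}=\Pi(s_m/\ee_x)+\OL(p^{-1/2}).
\]
The first term does not depend on $\uu$, and lies within $\delta/2$ of $z_{\iota_m}$ by Lemma \ref{l:sections}(c). So for large $p$ the map $\uu\mapsto\uu'$ is a contraction of $\mathcal U$. From now on, $\uu$ is its fixed point.

\begin{prop}\label{p:exact}
For all $m\in\Z$ and $x\in\Lambda$,
\[
\db_m\sigma_m=E_m\ \text{ on }X,\qquad \sigma_m=U_{m,x}\ff_{m,x}\ \text{ on }B_x .
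\]
The objects $u_{m,x}$, $\tau_{m,x}$ and $\sigma_m$ depend continuously on $\theta$. Shifting $\theta$ shifts the index $m$.
\end{prop}

\begin{proof}
Fix $m$, and let $M=\max_x\|\rho_{m,x}\|_{H^5(B)}$. We must show that $M=0$ and $\psi_m=0$. Subtracting \eqref{e:frame} from \eqref{e:sigma} gives
\[
(\db\rho_{m,x}+b_{m,x}\rho_{m,x})\,\ff_{m,x}=-\db^*\psi_m\quad\text{on }B_x .
\]
At the fixed point, $\Pi\rho_{m,x}=0$. So \eqref{e:ball} and \eqref{e:sizes} imply
\begin{equation}\label{e:M}
M\le C\big(p^{-1}M+\|\psi_m\|_6\big).
\end{equation}
By \eqref{e:square} and \eqref{e:frame}, $\db_mE_m=\sum_x\mu_{m,x}U_{m,x}\ff_{m,x}$. Applying $\db_m$ to the equation in \eqref{e:sigma}, we therefore get
\[
\Box\psi_m=\db\db^*\psi_m=-\sum_{x\in\Lambda}\mu_{m,x}\,\rho_{m,x}\,\ff_{m,x}-a_m\wedge\db^*\psi_m .
\]
Proposition \ref{p:box} with $q=2$ and $k=4$ yields
\begin{equation}\label{e:psi}
\|\psi_m\|_6\le C\big(p^{-1}M+p^{-1/2}\|\psi_m\|_6\big).
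\end{equation}
For large $p$, \eqref{e:M} and \eqref{e:psi} force $M=0$ and $\psi_m=0$.

The $m$-th component of $\uu'$ is a continuous function of the components of $\uu$ and $\theta$ with indices $m-1,m,m+1$. Start the iteration from $u_{m,x}=z_{\iota_m}$. Each component of each iterate is then continuous in $\theta$, and the convergence is uniform in $\theta$. This proves continuity. Every step commutes with the shift.
\end{proof}

\subsection{The solenoid}
Let $Z_m=\sigma_m^{-1}(0)$. By \eqref{e:sigma}, the sections $\sigma_m$ are bounded in $\mathscr C^2$ and uniformly transverse, and $\db\sigma_m=\mathcal O(p^{-1/2})$. So $Z_m$ is a closed oriented surface, Poincar\'e dual to $c_1(L_m)$. Its tangent planes are within $\mathcal O(p^{-1/2})$ of complex lines, and its $g$-area is $\mathcal O(p)$.

\begin{lemma}\label{l:conn}
For large $p$, the surface $Z_m$ is connected.
\end{lemma}

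\begin{proof}
Suppose that $Z_m$ is the disjoint union of closed surfaces $Z',Z''$ of $g$-areas $A',A''>0$. Let $c',c''$ be the $(1,1)$-parts of their classes. The remaining parts have norms $\mathcal O(p^{-1/2}A')$ and $\mathcal O(p^{-1/2}A'')$. We have
\[
Z'\cdot Z'=Z'\cdot Z_m=\int_{Z'}\frac{i}{2\pi}R_m=(1+o(1))\,pA' .
\]
Since $A'=\mathcal O(p)$, it follows that $c'^2\ge pA'/2$. Also $c'\cdot[\omega]>0$, and the same holds for $c''$. The Hodge index theorem gives $c'\cdot c''\ge\frac p2\sqrt{A'A''}$. But $Z'\cdot Z''=0$, so $c'\cdot c''=\mathcal O(A'A''/p)=\mathcal O(\sqrt{A'A''})$. This is impossible for large $p$.
\end{proof}

Let $\Delta_x\subset\Delta'_x\subset B_x$ be the bidiscs at $x$, and put
\[
Z_m^\circ=Z_m\setminus\bigcup_{x\in\Lambda}\Delta_x,\qquad
N_{m,x}=\{u_{m,x}u_{m+1,x}=\tau_{m,x}\}\cap\Delta'_x\quad(x\in\Lambda_m).
\]
Outside the $\Delta_x$, Proposition \ref{p:exact} gives $\db\sigma_m=-a_m\sigma_m$. Thus $\db\sigma_m=0$ along $Z_m^\circ$, which is therefore a smooth complex curve. By the same proposition, $Z_m\cap B_x=\{U_{m,x}=0\}$. Lemma \ref{l:neck} now shows that $Z_m^\circ$ is $Z_m$ with finitely many discs removed, and that
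\begin{equation}\label{e:glue}
N_{m,x}\setminus\Delta_x=(Z_m^\circ\cap\Delta'_x)\sqcup(Z_{m+1}^\circ\cap\Delta'_x).
\end{equation}

Take the abstract disjoint union of all the $Z_m^\circ$ and $N_{m,x}$, and glue along the annuli \eqref{e:glue}. Every end of every piece is glued exactly once. We obtain a Riemann surface $C_\theta$ without boundary and a holomorphic immersion $C_\theta\to X$. By Lemma \ref{l:conn}, $C_\theta$ is connected.

Now let $\theta$ vary. The union over $\theta$ of each piece is a subspace of $\Theta\times X$. We glue these subspaces in the same way to topologize $\mathcal C=\bigsqcup_\theta C_\theta$. The defining equations of the pieces are non-singular and depend continuously on $\theta$ in $\mathscr C^1$. By the implicit function theorem, near each point of $\mathcal C$ the curves are holomorphic graphs over a fixed disc, and these graphs depend continuously on $\theta$. So $\mathcal C$ is a lamination whose transversals are open subsets of $\Theta$.

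The shift acts on $\mathcal C$ and preserves the map to $X$. The action is free and proper, because it translates the index $m$ of the pieces. The closure of the family $Z_0^\circ$, together with the families $N_{0,x}\cap\Delta_x$, is a compact fundamental domain. Hence
\[
\mathcal S=\mathcal C/\Z
\]
is a holomorphic solenoid in $X$. It is minimal because the $C_\theta$ are connected and $\Theta$ is minimal. The shift invariant measure $\nu$ defines a holonomy invariant transverse measure on $\mathcal S$.

\begin{proof}[Proof of Theorem \ref{t:main}]
It remains to estimate the current of $\mathcal S$, which is
\[
T_p=\int_\Theta\Big([Z_0^\circ]+\sum_{x\in\Lambda_0}[N_{0,x}\cap\Delta_x]\Big)\,d\nu(\theta).
\]
For $x\in\Lambda_0$, consider the current $W_x=[N_{0,x}]-[Z_0]-[Z_1]$ in $\Delta'_x$. It is closed and, by \eqref{e:glue}, supported in $\Delta_x$. We extend it by zero. Since $\nu$ is shift invariant,
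\[
\int_\Theta\sum_{x\in\Lambda_0}[Z_1\cap\Delta_x]\,d\nu=\int_\Theta\sum_{x\in\Lambda_{-1}}[Z_0\cap\Delta_x]\,d\nu .
\]
Therefore
\begin{equation}\label{e:T}
T_p=\int_\Theta\Big([Z_0]+\sum_{x\in\Lambda_0}W_x\Big)\,d\nu .
\end{equation}

The mass of $W_x$ for $g_p$ is bounded. So $W_x$ is the boundary of a cone of $g$-mass $\mathcal O(p^{-3/2})$. There are $\mathcal O(p^2)$ points $x$, and hence
\[
\Big|\sum_{x\in\Lambda_0}W_x(\phi)\Big|\le C\sqrt p\,\|d\phi\|_{L^\infty(g)} .
\]
Next, as in \cite{Don}, we use the identity of currents
\[
[Z_0]=\frac{i}{2\pi}R_0+\frac1{2\pi}\,d\operatorname{Im}\frac{\nabla\sigma_0}{\sigma_0}.
\]
By uniform transversality and the $\mathscr C^2$-bound, the integral of $|\nabla\sigma_0|/|\sigma_0|$ over each unit ball of $g_p$ is bounded. The norm of $\nabla\sigma_0/\sigma_0$ in $L^1(X,g)$ is thus $\mathcal O(\sqrt p)$, and
\[
\Big|\int_{Z_0}\phi-\frac{i}{2\pi}\int_XR_0\wedge\phi\Big|\le C\sqrt p\,\|d\phi\|_{L^\infty(g)} .
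\]
Finally, \eqref{e:Rm} and the invariance of $\nu$ give $\int_\Theta\frac{i}{2\pi}R_0\,d\nu=p\omega$. Inserting these facts in \eqref{e:T} proves \eqref{e:main}. For closed $\phi$, that estimate says that $T_p$ lies in the class $p[\omega]$.
\end{proof}

\section{Classes and currents on compact surfaces}\label{s:appl}

The transverse measure can be multiplied by a positive constant. So Theorem \ref{t:main} says that every K\"ahler form on a compact surface is a weak limit of solenoidal currents in its own class.

\begin{proof}[Proof of Theorem \ref{t:hodge}]
Let $\alpha$ be a closed real $(1,1)$-form. For large $t$, both $\alpha+t\omega$ and $t\omega$ are K\"ahler forms. Apply Theorem \ref{t:main} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}]
The weak topology is metrizable on positive currents of bounded mass. It therefore suffices to approximate the given current $T$ by K\"ahler forms.

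For $c>0$, let $E_c$ be the set where the Lelong number of $T$ is at least $c$. It is analytic by Siu's theorem, hence finite because $T$ has no mass on curves. By Demailly's regularization theorem \cite[Theorem 1.1]{De92}, $T$ is a weak limit of closed currents $T_{c,k}$ in its class, smooth outside $E_c$, with
\[
T_{c,k}\ge-(Ac+\varepsilon_k)\,\omega .
\]
Here $\varepsilon_k\to0$, and $A$ depends only on $(X,\omega)$. Add small multiples of $\omega$ and let $c\to0$. We are reduced to the case where $T\ge\varepsilon\omega$ for some $\varepsilon>0$ and $T$ is smooth outside a finite set.

Near each point of this set, write $T=i\partial\db v$ in a coordinate ball. Replace $v$ by $v+\chi_0(v_t-v)$, where $v_t$ is the standard mollification of $v$ and $\chi_0$ is a cutoff function equal to $1$ near the center. Where $\chi_0=1$, the result is smooth and strictly plurisubharmonic. On the rest of the support of $\chi_0$, we have $v_t\to v$ in $\mathscr C^2$. For small $t$ we thus obtain K\"ahler forms, and they converge weakly to $T$.
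\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crit}]
If $X$ is K\"ahler, Theorem \ref{t:main} provides the current. If it is not, then $b_1(X)$ is odd and $b^+(X)=2\dim H^0(X,K_X)$ \cite[Chapter IV]{BHPV}. The real parts of the holomorphic $2$-forms then span a maximal positive definite subspace of $H^2(X,\R)$. The class of a closed real $(1,1)$-current $T$ is orthogonal to this subspace, so $[T]^2\le0$.
\end{proof}

\end{document}
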